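# Robust historic behavior of surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that historic behavior can survive every small smooth perturbation, already on surfaces. For all sufficiently large $r$, including $r=\infty$, every closed manifold of dimension at least two carries a non-empty $C^r$-open set of diffeomorphisms with a wandering domain on which time averages diverge at every point. This answers Takens' last problem with an open class, in the lowest possible dimension. On surfaces, the same property holds on an open and dense subset of the absolute Newhouse domain. The mechanism is a planar map which contains a small copy of itself, arranged so that the effects of any perturbation on the copy almost cancel.

## 1. Introduction

### 1.1. Motivations

Let $f$ be a diffeomorphism of a closed manifold $M$. Following Ruelle [Ru01], a point $x\in M$ has *historic behavior* if its empirical measures

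$$\delta^n_{x,f}=\frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)}$$

do not converge. Takens' last problem [Ta08] asks for persistent classes of smooth systems in which such points form a set of positive Lebesgue measure.

Colli and Vargas [CV01] produced wandering domains with historic behavior near a horseshoe with a homoclinic tangency. Kiriki and Soma [KS17] proved that they occur for a dense subset of every Newhouse domain of surface diffeomorphisms, for $2\le r<\infty$. Berger and Biebler [BB23] treated the $C^\infty$ and analytic cases. Higher-dimensional versions appear in [Ba22, Ya26].

Kiriki, Nakano and Soma [KNS] identified a common mechanism, *pluripotency*: a small perturbation makes a set of positive measure follow a prescribed orbit. They proved that pluripotency can be robust; see also [KLNSV25, ST26]. In all these results, historic behavior appears only after a final perturbation, which imposes infinitely many conditions. It is therefore obtained for a dense class of maps. Whether historic behavior itself can be robust is stated as an open problem in [KNS, Subsection 1.1]. The purpose of this paper is to solve that problem in every dimension $\ge2$.

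### 1.2. Robustness of historic behavior

**Definition 1.1** (historic wandering domain). A non-empty connected open set $D\subset M$ is a *historic wandering domain* for $f$ if:

1. the sets $f^i(D)$, $i\ge0$, are pairwise disjoint;
2. $\operatorname{diam}f^i(D)\to0$;
3. every point of $D$ has historic behavior.

**Theorem A** ($C^r$-robustness of historic behavior). *There is an integer $r_0$ with the following property. If $M$ is a closed manifold with $\dim M\ge2$ and $r_0\le r\le\infty$, then there is a non-empty open set $\mathcal O\subset\mathrm{Diff}^r(M)$ such that every $f\in\mathcal O$ has a historic wandering domain.*

The *absolute Newhouse domain* of a surface [Tu15] is the open set of diffeomorphisms having a wild horseshoe which contains an area-contracting and an area-expanding periodic orbit.

**Theorem B** (open density). *Let $M$ be a closed surface and $r_0\le r<\infty$. Every element of an open and dense subset of the absolute Newhouse domain of $\mathrm{Diff}^r(M)$ has a historic wandering domain.*

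**Remark 1.2.**

- The dimension is optimal, since Morse–Smale diffeomorphisms of the circle are dense.
- Palis [Pa00] conjectured that, for a dense set of diffeomorphisms, the basins of physical measures cover almost every point. This fails for every element of $\mathcal O$.
- The constant $r_0$ is absolute but large, and we do not estimate it.

### 1.3. Self-reproduction and cancellation

We construct a map $\mathbf g$, defined on finitely many squares, which reproduces itself in small coordinates. One step of the copy is a long orbit segment of $\mathbf g$. A perturbation acts many times along this segment, and the segment is designed so that these contributions almost cancel. The copy is then less perturbed than the original, and the process can be repeated forever.

The main difficulty is that the instructions for the cancellation must be stored in the position of the point, and reading them produces further errors. We use two counters, one in each coordinate. The error made in reading either counter depends smoothly on the other. Each counter can therefore direct the cancellation of the errors made in reading the other.

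Several ideas come from other fields. Self-simulation with error correction is due to Gács [Ga01]; see also [DRS12]. The realization of Turing machines by planar maps is due to Moore [Mo91]; see [CMPP21] for reversible machines. Recursive cancellation of unknown systematic errors is used in quantum control [KLV10, BG21]. The use of commutators to make very small corrections comes from the Solovay–Kitaev algorithm [DN06].

### 1.4. Further discussions and outline of this paper

Our maps contract area in some places and expand it in others, and the proof uses many derivatives.

**Question 1.3.** Can historic behavior be robust for area-contracting surface diffeomorphisms, or for surface diffeomorphisms in the $C^2$ topology?

Sections 2–4 develop the cancellation of errors and involve no computation theory. Sections 5 and 6 construct $\mathbf g$. Section 7 shows that $\mathbf g$ is an attracting fixed point of a renormalization operator. Theorems A and B are proved in Section 8.

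Parameters are chosen in this order: an integer $k\ge2$, a small number $\theta=2^{-m}$, and a large integer $n$. The letter $C$ denotes **absolute** constants, which may change from line to line but never depend on $k,\theta,n$. Constants in $O(\cdot)$ may depend on $k$, and are smaller than $\theta^{-1}$ once $\theta$ is small.

## 2. Words and their errors

This section fixes the elementary maps used in all later constructions.

### 2.1. Letters and noise

Consider the identity $I$ and the following maps, together with their inverses:

$$D_x=(2x,y),\quad T_x=(x+1,y),\quad S_y=(x,y+x),\quad G=\Big(\frac{x}{1+x/8},\,y\Big),$$

$$D_y=(x,2y),\quad T_y=(x,y+1),\quad S_x=(x+y,y).$$

Those in the first row are *$x$-letters*, and those in the second row are *$y$-letters*. The map $G$, defined for $x>-8$, is the time-one map of the flow $G^\tau$ of $-\frac18x^2\partial_x$.

We work with several copies of the plane, called *lanes*. Each lane has its own copy of these maps, its *local letters*. A *wire* $a$ is a letter which goes from one lane to another and is the identity in coordinates. It comes with a reverse wire $\bar a$.

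A *word* $w=e_1\cdots e_L$ is applied from left to right. Its *partial maps* are $w_s=e_s\circ\cdots\circ e_1$. Its *value* $w_L$ is also denoted by $w$.

A *noise* $\nu$ assigns a vector field $\nu_e$ to each letter $e$. Replacing each $e$ by $e\circ(\mathrm{id}+\varepsilon\nu_e)$ replaces $w$ by $w\circ(\mathrm{id}+\varepsilon E_w(\nu))$ to first order, where

$$E_w(\nu)=\sum_{s=1}^{L}w_{s-1}^*\nu_{e_s},\qquad \phi^*\nu=(D\phi)^{-1}\,\nu\circ\phi .$$

We call $E_w(\nu)$ the *error* of $w$. Given a vector field $u_v$ on each lane $v$, the *coboundary* $\delta u$ is the noise $(\delta u)_e=u_v-e^*u_{v'}$, where $e$ goes from $v$ to $v'$. It corresponds to a change of coordinates, and it telescopes: $E_w(\delta u)=u_v-w^*u_{v'}$ for any word $w$ from $v$ to $v'$.

### 2.2. Translating, zooming and squeezing

The word $D_y^{-m}S_xD_y^m$ has value $(x+\theta y,y)$. Its commutator with the vertical translation by $c$ is the horizontal translation by $\theta c$. The same holds with the axes exchanged. Hence, for $1\le j\le k$, the translations by $\pm\theta^j$ along either axis are values of words of length $O(m)$. The partial maps of these *translation words* are affine with coefficients $O(1)$, and their inverse derivatives are $O(\theta^{-1})$.

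For a local letter $g$, define a *zoom word* $Z(g)$ with value $z\mapsto\theta g(z/\theta)$ as follows.

- If $g$ is linear, it is $g$ itself.
- If $g$ is a translation, it is the corresponding translation word with $j=1$.
- If $g=G^{\pm1}$, it is $g$ repeated $\theta^{-1}$ times.

We prefix letters $I$ so that all zoom words have the same length, and extend $Z$ to words by concatenation.

Put $p_0=(0,0)$ and $p_1=(1,0)$.

**Lemma 2.1.** *There are a word $\Psi$ fixing $p_0,p_1$ and a small negative power $\kappa$ of $2$ such that $\|D\Psi\|\le\frac12$ on the complex polydisks of radius $8\kappa$ about $p_0,p_1$. The partial maps of $\Psi$ send the real parts of these polydisks into $(-2,2)^2$.*

*Proof.* The word $H=G^8S_yG^{-8}D_x^{-1}S_y^{-1}D_x$ has value $(x,y+\phi(x))$, where $\phi(x)=\frac{x}{1+x}-\frac x2$. It fixes $p_0$ and $p_1$, where $\phi'$ equals $\frac12$ and $-\frac14$.

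The derivative of $HS_xH^{-2}S_x$ at these points has upper left entry $1-2(\phi')^2$, which is $\frac12$ or $\frac78$. After appending $D_y^{-j}$ with $j$ large, both derivatives have spectral radius less than one. Let $\Psi$ be a large power of this word, and take $\kappa$ small. ∎

We set $Q=[-4,4]^2$ and $Q_d=p_d+\kappa Q$ for $d=0,1$.

## 3. Cancellation of finite-dimensional noise

In this section we show that a word with trivial value can be given a prescribed error, and we identify the noises which no such word detects.

Here letters act on their full domains, which are planes or half-planes. Fix a base lane and a finite-dimensional space $\mathcal N$ of real-analytic noises, depending only on $k$.

**Definition 3.1** (invisible noise). A *relation at $p$* is a word from the base lane to itself which is defined and equal to the identity near $p$. A noise is *invisible* if, for every $p$, every relation at $p$ has zero error near $p$.

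Let $V^j$ be the space of linear maps from $\mathcal N$ to the $j$-jets of vector fields at $0$ which vanish on all invisible elements of $\mathcal N$.

**Lemma 3.2** (prescribed errors). *Let $\theta$ be small, $\Lambda\in V^k$, and let $L\ge\theta^{-3}(1+\|\Lambda\|)$ be an integer. There is a relation $r$ at $0$ of length exactly $L$ with*

$$\|j^kE_r-\Lambda\|=O(\theta^k).$$

*On a neighborhood of $0$ independent of $\theta$, we have $r_s=O(1)$ and $(Dr_s)^{-1}=O(\theta^{-1})$, together with their derivatives of any fixed order. Each letter is applied within a compact subset of its domain independent of $\theta$.*

*Proof. Step 1.* Consider the maps $j^{k+1}(\gamma^*E_r)$, where $r$ is a relation at a dyadic point $p$ and $\gamma$ is a word of local letters with $\gamma(0)=p$. We claim that they generate $V^{k+1}$ as a convex cone. Let $\mathcal K$ be the closure of the cone they generate.

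Take $\gamma=T_p\circ A_j\circ\gamma_0$, where $T_p$ is the translation by $p$, $A_j=\pm\operatorname{diag}(4^{-j},2^{-j})$ and $\gamma_0(0)=0$. As $j\to\infty$,

$$4^{-j}\gamma^*E_r(\nu)\longrightarrow\pm\lambda(\nu)\,\gamma_0^*\partial_x ,$$

where $\lambda(\nu)$ is the first component of $E_r(\nu)(p)$. Inserting a quarter turn gives the same for the second component. The common kernel of these functionals $\lambda$ is the space of invisible noises. So $\mathcal K=V^{k+1}$ will follow if the span $W$ of the jets $\gamma_0^*\partial_x$ contains all jets.

The space $W$ is graded, being invariant under dilations. The powers $S_x^j,S_y^j,G^j$ act on jets polynomially in $j$. Hence $W$ is invariant under brackets with $y\partial_x$, $x\partial_y$ and $x^2\partial_x$. It contains the constant fields.

The homogeneous fields of degree $j+1$ are the sum of two non-isomorphic irreducible $\mathfrak{sl}_2$-modules: the divergence-free fields and the multiples of $x\partial_x+y\partial_y$. The field $[x^2\partial_x,y^j\partial_x]=-2xy^j\partial_x$ lies in neither. By induction on $j$, the space $W$ contains all jets. A dense convex cone in a finite-dimensional space is the whole space, so the claim follows.

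*Step 2.* Fix finitely many $F_i=\gamma_i^*E_{r_i}$ whose $(k+1)$-jets positively span $V^{k+1}$. Then $\sum\alpha_ij^kF_i=0$ for some numbers $\alpha_i>0$. Both the $k$-jets of the $F_i$ and those of the $\partial_xF_i$ span $V^k$.

For each $i$ and each $c\in\{0,\pm\theta,\dots,\pm\theta^k\}$, form a word which translates horizontally by $c$, applies $\gamma_i$, and retraces its steps. Concatenate these words into a *skeleton*. It has length $O(m)$ and error $O(\theta^{-2})$. Inserting one copy of $r_i$ at the turning point $(i,c)$ adds

$$j^kF_i+c\,j^k\partial_xF_i+O(c^2)$$

to the jet of the error, and changes nothing else.

Write the difference between $\Lambda$ and the jet of the skeleton error as $\sum c_ij^kF_i$, with $c_i=O(\|\Lambda\|+\theta^{-2})$. Choose $t$ so that inserting $t\alpha_i+c_i$ copies of each $r_i$ would give total length $L$. These numbers are bounded below by a positive multiple of $\theta^{-3}$. Round them down, make the insertions at the points $(i,0)$, and add $O(1)$ letters $I$ to reach length $L$. The remaining discrepancy is $O(1)$ and lies in $V^k$.

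*Step 3.* Suppose that the discrepancy is $O(\theta^{j-1})$, where $1\le j\le k$. Express it through the $j^k\partial_xF_i$ and round the coefficients to multiples of $\theta^j$. Accordingly, move $O(\theta^{-1})$ copies of each $r_i$ from $(i,0)$ to $(i,\pm\theta^j)$. The length is unchanged, and the discrepancy becomes $O(\theta^j)+O(\theta^{2j-1})=O(\theta^j)$. After $k$ rounds it is $O(\theta^k)$.

The bounds on partial maps follow from those for translation words, since the words $\gamma_i,r_i$ are fixed. ∎

**Lemma 3.3** (rigidity). *Consider a single lane. An invisible analytic noise which is polynomial on the affine letters equals $\delta u$ for a polynomial vector field $u$.*

*Proof.* The error of a word in the affine letters depends only on its value $g$. Denote it by $c(g)$, so that $c(g\circ h)=c(h)+h^*c(g)$.

Let $H=2\,\mathrm{id}$. Since $H^*$ multiplies fields of degree $j$ by $2^{j-1}$, we may subtract a coboundary so that $c(H)$ is linear. For a dyadic translation $T$ by a vector $p$, the identity $H\circ T=T^2\circ H$ gives

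$$c(T)+T^*c(H)=c(H)+H^*\big(c(T)+T^*c(T)\big).$$

Comparing top degrees shows that $c(T)$ is constant, and then that $c(H)(p)=0$. Thus $c(H)=0$. After subtracting the coboundary of a linear field, $c$ vanishes on all dyadic translations. For linear $g$, the field $c(g)$ is then invariant under these translations and under $H$, so it is zero.

Since $G$ commutes with $D_y$ and with vertical dyadic translations, $\nu_G=\alpha(x)\partial_x$. The relation $D_x^{-1}\circ G\circ D_x=G^2$ gives $D_x^*\nu_G=\nu_G+G^*\nu_G$. A non-zero solution of this equation has lowest term of degree two, and $x^2\partial_x$ is a solution. Hence $\nu_G=\varepsilon x^2\partial_x$ for some $\varepsilon$.

The word $J=T_x^{-1}G^8T_x^{-1}$ sends $x$ to $-1/x$. So applying $J$, $-\mathrm{id}$ and $D_x$ in this order, twice, gives a relation at $(1,0)$. Its first block $G^8$ is applied at $x=0$, where $\nu_G$ vanishes. Its second block is applied at $x=1$, where it has non-zero error unless $\varepsilon=0$. Thus $\nu_G=0$, and then $\nu_{G^{-1}}=0$. ∎

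## 4. An error-reducing substitution

In this section we replace each letter by a word which has the same effect on a smaller scale and a much smaller error. We then allow the noise to vary slowly with time.

From now on a local letter $g$ has domain $Q\cap g^{-1}(Q)$. A wire has domain $Q_0$ or $Q_1$, a *label* $0$ or $1$, and is declared either *splitting* or *merging*. Its reverse has the same domain. Two splitting wires with the same source and different labels may be declared *siblings*. So may two merging wires with the same target and different labels. Reverse wires are taken to be splitting, with label $0$ and no sibling.

### 4.1. The substitution

**Proposition 4.1.** *For small $\theta$ there are $L\le\theta^{-C}$ and, for each letter $e$, a word $\sigma(e)=e_1\cdots e_L$ with the same source and target, as follows. Put $\Phi_s(z)=\sigma(e)_s(\theta^2z)$ and $\widehat E_e(\nu)=\sum_s\Phi_{s-1}^*\nu_{e_s}$ on $\operatorname{dom}e$.*

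**(a)** *We have $\Phi_L=\theta^2e$. Each $\Phi_{s-1}$ takes values in $(-2,2)^2\cap\operatorname{dom}e_s$. If $e$ is local, all $e_s$ are local letters of its lane. If $e$ is a wire, they are $e$, $\bar e$ or local letters of its two lanes.*

**(b)** *We have $\|(D\Phi_{s-1})^{-1}\|_{C^k}\le\theta^{-C}$. Also $\|D\Phi_{s-1}\|_{C^k}=O(\theta^2)$, except when $e$ is a wire and $e_s$ is local, in which case it is $O(1)$.*

**(c)** *There is a linear map $\pi$ from the local noises of one lane to polynomial fields, with $\|\pi\nu\|_{C^k(Q)}\le\theta^{-C}\|\nu\|_{C^0}$, such that*

$$\|\widehat E_e(\nu)-(\delta\pi\nu)_e\|_{C^j}\le\theta^{j-C}\|\nu\|_{C^j}\qquad(0\le j\le k).$$

*This holds for all $\nu$ if $e$ is local, and for $\nu$ vanishing on local letters if $e$ is a wire.*

**(d)** *If $a_0,a_1$ are splitting siblings, then $\sigma(a_0),\sigma(a_1)$ agree until a common position, where they have $a_0,a_1$. At each later position, at least one of them has a local letter of its own target lane. The time-reversed statement holds for merging siblings.*

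*Proof. Step 1: the noise at scale $\theta$.* For a local letter $g$, put $\hat\nu_g(z)=\theta^{-1}E_{Z(g)}(\nu)(\theta z)$. We construct a finite-dimensional space $\mathcal N$, depending only on $k$, and a linear map $\nu\mapsto P\nu\in\mathcal N$ such that

$$\|P\nu\|\le\theta^{-C}\|\nu\|_{C^0},\qquad\|\hat\nu-P\nu\|_{C^j}\le\theta^{j-C}\|\nu\|_{C^j}\tag{4.1}$$

for $j\le k$, on any fixed compact subsets of the full domains.

Fix a Lagrange interpolation operator onto polynomials of degree less than $k$. It is bounded in the $C^0$ norm. On a fixed disk, its error in $C^j$ is bounded by a multiple of the $j$-th derivative of the function interpolated.

If $g$ is affine, $\hat\nu_g$ is a sum of terms $\theta^{-1}A^{-1}\nu_e(c+\theta Az)$ with $A=O(1)$ and $A^{-1}=O(\theta^{-1})$. We interpolate each term. We treat the padding letters of $Z(G)$ in the same way. The rest of $\hat\nu_G$ is

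$$\sum_{s=0}^{1/\theta-1}(G^{s\theta})^*q,\qquad q(z)=\theta^{-1}\nu_G(\theta z).$$

Replace $q$ by its interpolant $q_0$ and apply the Euler–Maclaurin formula. Up to $O(\theta^{k-1})\|q_0\|$ in $C^k$, the sum lies in the span of the fields

$$p,\qquad G^*p,\qquad\int_0^1(G^\tau)^*p\,d\tau,$$

where $p$ is polynomial of degree less than $2k$. The letter $G^{-1}$ is similar. This proves (4.1).

*Step 2: local letters.* By Lemma 3.3, there is a linear map $u$ from $\mathcal N$ to polynomial fields such that $\delta u(\nu)=\nu$ for invisible $\nu$.

Cut $Z(g)$ into blocks $c_i$: single letters if $g=G^{\pm1}$, and one block otherwise. Add blocks $I$ so that the number of blocks is the same for all $g$, at most $\theta^{-C}$, and large enough for Step 3.

The map $\nu\mapsto j^k\big(E_{c_i}(\nu)-E_{c_i}(\delta u(\nu))\big)$ belongs to $V^k$ and has norm at most $\theta^{-C}$. Lemma 3.2 gives a relation $r_i$ which cancels it up to $O(\theta^k)$. We choose all the words $r_ic_i$ of the same length, at most $\theta^{-C}$, and set

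$$\sigma(g)=Z(r_1c_1r_2c_2\cdots),\qquad \pi\nu(z)=\theta^{-1}u(P\nu)(\theta z).$$

Properties (a) and (b) follow from the bounds on partial maps. To prove (c), let $\|\nu\|_{C^0}\le1$. The field

$$E_{r_ic_i}(P\nu)-E_{c_i}(\delta u(P\nu))$$

has $C^{k+1}$ norm at most $\theta^{-C}$ near $0$, and its $k$-jet is at most $\theta^{k-C}$. It is pulled back by the map $z\mapsto\theta z$ followed by the preceding blocks. This map is $O(\theta)$ in $C^k$, and its inverse derivative is $O(\theta^{-1})$ in $C^k$. By Taylor's formula, the pullback is at most $\theta^{k-C}$ in $C^k$. The coboundary terms telescope, and (4.1) controls the contribution of $\hat\nu-P\nu$. This proves (c) for local letters.

*Step 3: wires.* Let $a$ have domain $Q_d$ and label $\beta$. Up to initial padding by letters $I$, put

$$\sigma(a)=(D_xD_y)^{2m}\,\Psi^{2m}\;w_0w_1\;a\;w_0'w_1'\;\Psi^{-2m}\,(D_xD_y)^{-2m}.$$

The words $w_0,w_1,w_0',w_1'$ have a common length, the same for all wires. They consist of letters $I$, with one exception, the *correction*. The correction is $w_\beta'$ if $a$ is splitting and $w_\beta$ if $a$ is merging. This gives (d).

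Let $\mathcal N'$ be the space of noises which are polynomial of degree less than $k$ on $a,\bar a$ and zero on local letters. No non-zero element of $\mathcal N'$ is invisible. Indeed, the relations $a\,g\,\bar a\,g^{-1}$ force $\nu_{\bar a}=-\nu_a$, and force $\nu_a$ to be invariant under all affine letters. The same argument works from the other lane.

Lemma 3.2 therefore gives a relation $r$, based in the lane of the correction, whose error has jet $-j^k\nu_a+O(\theta^k)\|\nu\|$ for $\nu\in\mathcal N'$. Replace the local letters of $r$ by their zoom words, and each wire $e$ of $r$ by $T_x^{d}eT_x^{-d}$. Surround the result by $T_x^{-d}$ and $T_x^d$, and pad it. This is the correction.

By Lemma 2.1 and Cauchy estimates, $\Psi^{2m}-p_d$ is $O(\theta^2)$ on $Q_d$ together with its derivatives. Its inverse derivative is at most $\theta^{-C}$ in $C^k$. This gives (a) and (b).

In the coordinate $(z-p_d)/\theta$, the noise on $a$ and $\bar a$ satisfies (4.1) with $\mathcal N'$ in place of $\mathcal N$, by interpolation. The set being transported has size $O(\theta)$ in this coordinate. The estimate of Step 2 now proves (c). ∎

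### 4.2. Slowly varying noise

We now give each lane a clock. Every letter takes one unit of time. A wire $a$ also shifts the clock by a constant, and $\bar a$ by the opposite constant. A noise is now a family $\nu_e(t,z)$, $t\in\mathbb R$, evaluated at the time when the letter is applied. Put

$$|\nu|_\ell=\sup_e\ \max_{i+|\alpha|\le k}\ \ell^{\,i}\,\|\partial_t^i\partial_z^\alpha\nu_e\|_{C^0}.$$

Let $\widehat E^n_e(t)$ be the error of $\sigma^n(e)$ started at time $t$, expressed in the coordinate $z$ of the point $\theta^{2n}z$.

Each partial map $\Phi$ of $\sigma^n(e)$, in this coordinate, is a composition of $n$ maps from Proposition 4.1(b). The exceptional case occurs at most once, since local letters expand into local letters. Thus, for large $n$,

$$\|D\Phi\|_{C^k}\le\theta^n,\qquad\|(D\Phi)^{-1}\|_{C^k}\le\theta^{-Cn}.\tag{4.2}$$

In particular, with no regularity in $t$ at all,

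$$\|\widehat E^n_e(t)\|_{C^j}\le\theta^{-Cn}\sup_{e',t'}\|\nu_{e'}(t',\cdot)\|_{C^j}\qquad(j\le k).\tag{4.3}$$

**Proposition 4.2.** *Let $n\ge k$ be large and $\ell\ge(L/\theta^2)^n$. There are polynomial fields $u_v(t)$, depending linearly on the local noise of the lane $v$ alone, with the following property. If $\sigma^n(e)$ starts in lane $v$ at time $t$ and ends in lane $v'$ at time $t'$, then*

$$\|\widehat E^n_e(t)-u_v(t)+e^*u_{v'}(t')\|_{C^k}\le\theta^{(k-C)n}|\nu|_\ell .$$

*Proof.* Put $\nu^0=\nu$ and $\ell_j=\theta^j\ell$. Given $\nu^j$, let $u^j_v(t)=\pi\nu^j_v(t)$ and

$$\nu_e^{j+1}(t)=\sum_s\Phi_{s-1}^*\nu^j_{e_s}(t_s)-u_v^j(t)+e^*u^j_{v'}(t').$$

Here each letter of $\sigma(e)$ lasts $L^j$ units, $t_s$ is the starting time of $e_s$, and $t'$ is the final time. Coboundaries telescope. So $\widehat E^n_e$ equals $\nu^n_e$ plus the coboundary of the sum $u$ of the rescaled fields $u^j$.

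Let $e$ be local. Write $\nu_e^{j+1}$ as the expression obtained by freezing all times at $t$, plus a remainder. Apply $\ell_{j+1}^{\,i}\partial_t^i\partial_z^\alpha$ with $i+|\alpha|\le k$.

For the frozen part, Proposition 4.1(c) in the norm $C^{k-i}$ gives the bound $\theta^i\,\theta^{k-i-C}|\nu^j|_{\ell_j}$.

In the remainder, (b) shows that $\ell_j^{\,i}\partial_t^i\partial_z^{\alpha'}\big(\nu^j(t_s)-\nu^j(t)\big)$ appears with a coefficient at most $\theta^{i+|\alpha'|-C}$. If $i+|\alpha'|=k$, this coefficient is at most $\theta^{k-C}$. Otherwise one more time derivative is available, and the difference gains a factor $L^{j+1}/\ell_j\le\theta^k$. The term $u^j(t')-u^j(t)$ is estimated in the same way, because $\pi$ is bounded on $C^0$. Hence

$$|\nu^{j+1}_{\rm local}|_{\ell_{j+1}}\le\theta^{k-C}|\nu^j_{\rm local}|_{\ell_j}.$$

For a wire, the same argument applies to the contribution of the wire noise, the clock shifts being constant. Bounding the contribution of the local noise directly gives

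$$|\nu^{j+1}_{\rm wire}|_{\ell_{j+1}}\le\theta^{k-C}|\nu^j_{\rm wire}|_{\ell_j}+\theta^{-C}|\nu^j_{\rm local}|_{\ell_j}.$$

Iterating these triangular inequalities and using $n\ge k$ proves the proposition. ∎

## 5. Networks

In this section we assemble lanes into a graph and check that the substituted words can share them.

**Definition 5.1** (network). A *network* is a finite directed graph without loops, whose vertices are lanes and whose edges are wires. Each vertex $v$ carries a word $g_v$ of local letters, padded to a common length $b$. We require the following.

- A vertex has at most two outgoing wires. If there are two, they are splitting siblings.
- A vertex has at most two incoming wires. If there are two, they are merging siblings.

The network is *geometric* if siblings have different domains and the partial maps of each $g_v$ send the domains of the incoming wires into $Q$.

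A wire cannot be both splitting and merging, but this is never a restriction, since we may subdivide edges.

A geometric network defines a map $\mathbf g$. For a wire $a$ from $v$ to $v'$, its *piece* is $P_a=\{v\}\times\operatorname{dom}a$, and

$$\mathbf g(v,z)=(v',g_{v'}(z))\qquad\text{on }P_a .$$

The pieces are pairwise disjoint, and so are their images.

Put $t_0=(b+1)L^n$, and let each edge shift the clock by $-t_0$. The *step* along $a$ is the word $\sigma^n(a\,g_{v'})$. It starts in lane $v$ at time $t_0$ and ends in lane $v'$ at time $t_0$.

The *outgoing class* of a letter is the letter itself, together with its splitting sibling if it has one. The *incoming class* is defined in the same way with merging siblings.

**Lemma 5.2.** *Over all steps of a network, the lane and the time determine the outgoing class of the next letter and the incoming class of the previous letter.*

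*Proof.* The time interval $[0,L^n]$ of a lane is used only by the words $\sigma^n(a)$ of its incoming wires. The interval $[L^n,t_0]$ is used only by its own word. The interval $[t_0,t_0+L^n]$ is used only by its outgoing wires. So only siblings can conflict. Proposition 4.1(d) passes to $\sigma^n$ by induction, and excludes such a conflict. ∎

These classes can be computed from the base $L$ digits of the time, using the table of $\sigma$ and the words $g_v$. This takes space $C\log t_0$ in addition to the tables.

## 6. A network which simulates itself

This section constructs a geometric network $\mathcal H$ whose map $\mathbf g$ contains a small copy of itself. Let $N=\theta^{-C_1n}$, where the absolute integer $C_1$ is so large that $N\ge\theta^{-n}(L/\theta^2)^n$.

### 6.1. The machine

We use reversible Turing machines in the sense of Bennett [Be73], whose local transition rules are injective.

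**Theorem 6.1** (Lange–McKenzie–Tapp [LMT00]). *If $F$ is computed by a deterministic Turing machine in linear space, then $\omega\mapsto(\omega,F(\omega))$ is computed by a reversible Turing machine in linear space.*

Running such a machine backward erases $F(\omega)$. Hence, if an injection $\Theta$ and its inverse are computable in linear space, then $\omega$ can be replaced by $\Theta(\omega)$ reversibly in linear space.

A reversible machine gives a geometric network as follows. Store $(x,y)\in(-2,2)^2$ as the point $2\kappa(x,y)$ of $Q_0$. A vertex can apply to $(x,y)$ any letter, or its conjugate by a quarter turn.

If $x$ is within $2\kappa$ of $0$ or $1$, we can branch on this alternative. To do so, pass to $(x,\kappa y)$ and use splitting wires with domains $Q_0,Q_1$. Merging wires undo such a branching. In particular, we can pop the bit $d$ from $x=d+\kappa x'$ and push it back, and similarly for $y$.

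Thus $x$ and $y$ are two stacks, which hold the tape to the right and to the left of the head. A transition pops a symbol, changes the control state and pushes a symbol. Reversibility means that this requires only splittings and mergings.

Our tape has a fixed length of $S$ bits. Below the two stacks lie real *registers* $X$ and $Y$. When the head is at the right end, $x=X$ and $y=\mathrm{const}+\kappa^SY$. There the machine has the following *instructions*.

- Apply $D_x^{\pm1}$, $T_x^{\pm1}$ or $G^{\pm1}$ to $X$.
- *Test* $X$: flip a designated bit if $X$ is near $1$, and leave it unchanged if $X$ is near $0$.
- Apply $S_y^{\pm1}$. Preceded by halvings of $X$ and followed by doublings, this gives $Y\mapsto Y\pm2^{-j}X$ for any $j\ge0$.

The symmetric instructions are available at the left end.

There are also two *idle instructions* $W_0,W_1$. The instruction $W_j$ runs a binary counter, on a separate segment of the tape, through all its $K$ values and back to zero. For each value it passes once through a vertex $J_j$ with trivial word. Nothing else uses $J_j$.

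The rest of the tape holds a string $\omega$ and workspace of size $C|\omega|$. One *cycle* computes an instruction from $\omega$, executes it, erases it, and replaces $\omega$ by $\Theta(\omega)$. The instruction does not depend on the test bit. A cycle starts at a merging vertex. This vertex pushes the bit $0$ if it is reached from the previous cycle, and $1$ if it is reached from outside.

The choice of instruction and the maps $\Theta^{\pm1}$ are given by one fixed linear-space algorithm, described in the next two subsections. The algorithm reads from $\omega$ the parameters, the table of $\sigma$ and the description of the network to be simulated. **The network of the machine is therefore independent of $k,\theta,n$**, and there is no circularity in giving it its own description.

Let $\mathcal H$ be this network together with an *entrance path*, whose wires have domain $Q_0$ until the final merging. The path starts at a vertex $\mathsf{in}$ with no incoming wire. It applies the halving map, and passes through two vertices $B_0,B_1$, in this order, with trivial words. It then applies an affine contraction, specified in Subsection 6.4, and enters the machine.

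We say that $J_j$ and $B_j$ have *mark* $j$. By subdividing, we arrange that marked vertices are not adjacent, and that each has one incoming and one outgoing wire. We take these wires to be splitting, with label $0$, domain $Q_0$ and no sibling.

### 6.2. Row and column operations

Put $A=8\kappa^{-2}$. Between operations, the registers have the form

$$X=\frac{i+\xi/A}{N},\qquad Y=\frac{t+\eta/A}{N}.$$

The integers $0\le i,t<N/2$ are the *column* and the *row*, and $z=(\xi,\eta)\in(-2,2)^2$ is the *data*. Apart from its constant tables, the tape then holds only a symbol from a finite set, the *port*.

The machine can add $\pm1/N$ to $X$, by the commutator of $Y\mapsto Y+1$ with $X\mapsto X\pm Y/N$. It can also decide whether $i=0$. Indeed, $G^8D_x$ sends $X$ to $2X/(1+X)$, and its $j$-th iterate sends $X$ to

$$\frac{2^jX}{1+(2^j-1)X}.$$

For $2^j=2N/\kappa$, this is within $\kappa$ of $0$ if $i=0$, and within $\kappa$ of $1$ if $i\ge1$. The machine tests this value and undoes the iterates. By testing and decrementing repeatedly, it moves $i$ from $X$ to the tape. The reverse procedure moves it back.

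A *column operation* moves $i$ to the tape and doubles $X$ until $X=\xi$. It may then apply an $x$-letter to the data or test $\xi$. It changes the port injectively, using $i$ and the test. Finally it restores the form of the registers.

A *row operation* does the same with $t$ and $y$-letters, but makes no test of the data. Depending on the port and on $t$, it may also change $t$, add a constant to $i$, and call an idle instruction.

These procedures consist of loops with counters bounded by $N$. Each counter starts at zero, and its final value is either known or kept. So they are reversible, and their state takes $C\log N$ bits. We take $|\omega|=C\log N$, which also accommodates the tables when $n$ is large. We shall take $K\le N^C$, so that $S\le C\log N$.

The *itinerary* of an operation is the sequence of pieces it visits. The essential property is the following.

$(\ast)$ *The itinerary of a column operation depends only on the port, the column and the outcome of the data test. The itinerary of a row operation depends only on the port and the row.*

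Let $h$ be a $C^k$ map from the pieces to $\mathbb R^2$, regarded as a perturbation of $\mathbf g$. Extend it linearly from each piece to a plane, with $C^k$ norm $O(\|h\|_{C^k})$.

**Lemma 6.2.** *Fix the itinerary of a column operation. The first-order error caused by $h$, in the data coordinates, is the restriction of a field $\nu(t,z)$ defined for all real $t$ and all $z$ in the domain of the letter concerned. It is linear in $h$ and satisfies*

$$|\nu|_N\le N^C\|h\|_{C^k}.$$

*The same holds for a row operation, with $i$ in place of $t$.*

*Proof.* The itinerary has length at most $N^C$, since a terminating computation does not repeat a configuration. Along it the row enters only affinely, and never enters the argument of $G^{\pm1}$. So each partial map has the form

$$(t,z)\longmapsto\Phi(z)+c\,t/N,\qquad |c|=O(1).$$

The map $\Phi$ is built from affine maps and the Möbius maps above. It is holomorphic and bounded on a fixed complex neighborhood of the domain. There $\|(D\Phi)^{-1}\|\le N^C$, since the stacks contribute a factor at most $\kappa^{-S}$ and the other scalings are polynomial in $N$. The error is the sum of the values of $h$ along the itinerary, multiplied by these inverse derivatives. Cauchy estimates give the bound. ∎

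### 6.3. The inner network

The steps of $\mathcal H$ will be timed by the column. Give the lanes of $\mathcal H$ disjoint intervals of $(b+2)L^n+1$ consecutive columns, so that a column encodes a lane and a time. We shall have $b\le C\log N$, so there is room when $n$ is large. A letter $e$ of $\mathcal H$ then changes the column by a constant $\Delta_e$. By Lemma 5.2, a column determines an outgoing class and an incoming class of letters of $\mathcal H$.

Each single letter of $\mathcal H$ will be executed by a closed path in a second network $\mathcal I$, whose steps are timed by the row. The network $\mathcal I$ has the following parts.

1. From a *root*, a binary tree of splitting wires leads to one leaf for each outgoing class.
2. A binary tree of merging wires leads to the root from one leaf for each incoming class, and from one additional leaf $\lambda$ with no incoming wire. In both trees the wires have domain $Q_0$, the words are trivial, and the branches are determined by the column. The leaf $\lambda$ is assigned to the column of the lane $\mathsf{in}$ at time $t_0$, where no letter arrives.
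3. For each letter $e$ of $\mathcal H$, a path joins its outgoing leaf to its incoming leaf. Its words have total value $z\mapsto\kappa e(z/\kappa)$. One of its wires, which has no sibling, adds $\Delta_e$ to the column; the reverse wire subtracts it.
4. If two letters of $\mathcal H$ are siblings, their paths split or merge through sibling wires with domains $Q_0,Q_1$. Here the data are magnified by $\kappa^{-1}$, and the branch is determined by testing $\xi$.

All other wires of $\mathcal I$ have domain $Q_0$. Thus each letter $e$ of $\mathcal H$ corresponds to a closed path $\gamma_e$ at the root, which does not depend on the column.

The machine executes the steps of $\mathcal I$ letter by letter, with the current lane of $\mathcal I$ as port and its time as row. Each letter takes three operations.

- A row operation replaces the lane by the outgoing class.
- A column operation determines the letter within its class, applies it if it is an $x$-letter, and replaces it by its incoming class.
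- A row operation applies it if it is a $y$-letter, updates the row and the column, and replaces the class by the target lane.

By Lemma 5.2, these operations and their inverses are well defined and computable in space $C\log N$. When a wire is used again inside a correction, the same column or the same data test selects it again.

If the source of $e$ has mark $j$, then exactly one row operation of $\gamma_e$ also calls $W_j$. We place the call at time $L^n$ in a lane of $\mathcal I$ belonging only to $\gamma_e$. There are no other calls.

Finally, we add a port $\star$ which no operation produces. A row operation turns it into the lane $\lambda$, at the starting time of the step leaving $\lambda$. The entrance bit is $1$ exactly at the beginning of that operation, so it can be erased reversibly. This completes the description of the algorithm.

### 6.4. The copy and the entrance

For a vertex $v$ of $\mathcal H$, let $\chi_v(z)$ be the following state of the machine. Its column encodes the lane $v$ at time $t_0$. Its port is the root of $\mathcal I$, its row is the starting time of a step, and its data are $\kappa\theta^{4n}z$. The map $\chi_v$ is affine.

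For each wire $a$ from $v$ to $v'$, the machine executes the step along $a$. So there is an itinerary, of some length $q_a$, such that

$$\mathbf g^{q_a}\circ\chi_v=\chi_{v'}\circ g_{v'}\qquad\text{on }\operatorname{dom}a.\tag{6.1}$$

The orbits involved stay in the interiors of pieces of the machine.

We now specify the contraction in the entrance path. It sends $Q_0$ to states with port $\star$, with the column of $\mathsf{in}$ and the row of $\lambda$ given above, and with data in the interior of $\kappa\theta^{4n}Q_0$. From there the machine follows $\mathcal I$ from $\lambda$ to the root. Consequently, if $P_{\sf in}$ denotes the first piece of the entrance path,

$$\text{an iterate of }\mathbf g\text{ maps }P_{\sf in}\text{ into the interior of }\chi_{\sf in}(Q_0).\tag{6.2}$$

We call this orbit segment the *entrance itinerary*.

The contraction is written as a word which repeatedly adds a binary digit to each coordinate and halves. This word has length at most $C\log N$. Its letters are determined by the initial tape and the two counters, so the algorithm computes them from its own tables. They need not be stored. All other words of $\mathcal H$ have bounded length, and we may take $b\le C\log N$.

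It remains to choose $K$. Call a wire *unmarked* if neither end is marked. The itinerary of an unmarked wire calls no idle instruction. It meets the counter segment only when crossing the tape and in the halving loops for shears. Its length is therefore at most $N^{C_2}(1+\log K)^2$, where $C_2$ is absolute and independent of $K$. We take $K=N^{C_2+1}$. For large $n$ there is then a number $q_0$ with

$$q_a\le q_0<K\qquad\text{for every unmarked wire }a.\tag{6.3}$$

## 7. The renormalization operator

In this section we show that the copy (6.1) of a perturbation of $\mathbf g$ is closer to $\mathbf g$ than the perturbation itself, after a change of coordinates.

Let $f=\mathbf g+h$ on the pieces. For a wire $a$ from $v$ to $v'$, let $E_a(h)$ be the first-order error of $\chi_{v'}^{-1}\circ f^{q_a}\circ\chi_v$.

**Proposition 7.1.** *There are polynomial fields $U_v$, depending linearly and continuously on $h$, such that for every wire $a$ from $v$ to $v'$,*

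$$\|E_a(h)-U_v+g_{v'}^*U_{v'}\|_{C^k}\le\theta^{(k-C)n}\|h\|_{C^k}.$$

*Proof.* Let $\|h\|_{C^k}=1$. Recall that $N^C$ is of the form $\theta^{-Cn}$. Consider the execution of a letter $e$ of $\mathcal H$ starting in column $i$. Its error is the sum of a part due to column operations and a part due to row operations.

For the column part, regard a lane of $\mathcal I$ together with a column as a lane in its own right. By $(\ast)$ and Lemma 6.2, column operations define a noise on these lanes. Its time variable is the row, and its norm $|\cdot|_N$ is at most $N^C$. Letters which are never executed are given zero noise. Apply Proposition 4.2 to each letter along $\gamma_e$. The column part takes the form

$$u_i-e^*u_{i+\Delta_e}+\rho_{e,i},\qquad\|\rho_{e,i}\|_{C^k}\le\theta^{(k-C)n}.$$

The polynomial field $u_i$ depends only on the noise of the root lane in column $i$. In particular, it does not depend on $e$.

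The sequence of row operations along $\gamma_e$ and their itineraries do not depend on $i$. Apply Lemma 6.2 to them, and use (4.3) for each derivative in $i$. The row part is then a field $\nu_e(i,z)$, defined for real $i$, with

$$|\nu|_N\le\theta^{-Cn}.$$

Now sum over the letters of the step along $a$. The partial maps of $g_{v'}$ have bounded derivatives, and their inverse derivatives are at most $N^C$. There are three contributions.

- The terms $u_i-e^*u_{i+\Delta_e}$ telescope to a coboundary.
- By (4.3), the terms $\rho_{e,i}$ contribute at most $\theta^{(k-C)n}$.
- The fields $\nu_e$ form a noise on $\mathcal H$ whose time variable is the column. By Proposition 4.2, they contribute a coboundary and a remainder of size at most $\theta^{(k-C)n}$.

Let $U_v$ be the sum of the two rescaled fields which define these coboundaries at the lane $v$ and time $t_0$. ∎

For small $h$, put $\chi_v^f=\chi_v\circ(\mathrm{id}-U_v)$, and define the *renormalization* of $f$ by

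$$\mathcal Rf=(\chi^f_{v'})^{-1}\circ f^{q_a}\circ\chi_v^f\qquad\text{on }P_a .$$

**Proposition 7.2** (attracting fixed point). *There are $k,\theta,n$ and $\varepsilon_0>0$ such that, whenever $\|f-\mathbf g\|_{C^k}<\varepsilon_0$,*

$$\|\mathcal Rf-\mathbf g\|_{C^k}\le\tfrac12\|f-\mathbf g\|_{C^k}.$$

*Proof.* In this proof, the constant in $O(\|h\|^2)$ may depend on all parameters, and $\|h\|=\|h\|_{C^k}$. Put $\Phi_s=\mathbf g^s\circ\chi_v$ and $\Phi_s^f=f^s\circ\chi_v^f$. Let $\Gamma_s$ be the remaining unperturbed map $\chi_{v'}^{-1}\circ\mathbf g^{q_a-s}$ along the itinerary.

For small $h$ the itinerary persists, and $\Phi_s^f-\Phi_s$ is of order $\|h\|$ in $C^k$. The maps $\Gamma_s$ are smooth. Telescoping therefore gives, in $C^k$,

$$\chi_{v'}^{-1}\circ\Phi^f_{q_a}-g_{v'}\circ(\mathrm{id}-U_v)=\sum_sD\Gamma_s(\Phi_s)\,h\circ\Phi^f_{s-1}+O(\|h\|^2).$$

If $\Phi^f_{s-1}$ is replaced by $\Phi_{s-1}$, the sum becomes $Dg_{v'}\,E_a(h)$. This replacement costs $O(\|h\|^2)$, except in the terms where all $k$ derivatives fall on $h$.

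For those terms, (4.2) and the proof of Lemma 6.2 give

$$\|D\Phi_s\|=O(\theta^n),\qquad\|D\Gamma_s\|\le\theta^{-Cn},\qquad q_a\le\theta^{-Cn}.$$

So their total is at most $\theta^{(k-C)n}\|h\|$. Together with Proposition 7.1, this yields

$$\|\mathcal Rf-\mathbf g\|_{C^k}\le\theta^{(k-C)n}\|h\|+O(\|h\|^2).$$

Since $C$ is absolute, we may fix $k\ge C+1$. Then we choose $\theta$, $n$ and $\varepsilon_0$ in this order. ∎

We set $r_0=k$. After decreasing $\varepsilon_0$, we may assume that $\|D\Phi_s^f\|\le\frac12$ for all $s$. We may also assume that the entrance itinerary persists and carries $P_{\sf in}$ into $\chi_{\sf in}^f(Q_0)$, by (6.2).

## 8. Proofs of Theorems A and B

Place the lanes' copies of $Q$ disjointly in the plane. The map $\mathbf g$ consists of finitely many orientation-preserving embeddings of disjoint squares with disjoint images. By the disk theorem, it extends to a compactly supported $C^\infty$ diffeomorphism isotopic to the identity. Hence we may regard it as a diffeomorphism of any surface.

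*Proof of Theorem A.* First let $\dim M=2$. Let $\mathcal O$ be the set of $f\in\mathrm{Diff}^r(M)$ with $\|f-\mathbf g\|_{C^k}<\varepsilon_0$ on the pieces. This set is open and non-empty. For $f\in\mathcal O$, all the maps $f_j=\mathcal R^jf$ are defined and satisfy the same inequality. We show that $D=\operatorname{Int}P_{\sf in}$ is a historic wandering domain.

Under $f_j$, the set $P_{\sf in}$ follows the entrance itinerary and lands in the copy of $P_{\sf in}$ for $f_{j+1}$. Thus the $f$-orbit of $D$ consists of the entrance itineraries of levels $0,1,2,\dots$ in succession. A piece of level $j$ is expanded into pieces of level $0$ by applying the itineraries (6.1) $j$ times.

The orbit never returns to $P_{\sf in}$, so the sets $f^i(D)$ are pairwise disjoint. During level $j$, each of them lies in the image of a piece under a composition of $j$ maps with derivative at most $\frac12$. Hence their diameters tend to zero.

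Call the two wires through a marked vertex a *passage*. The itineraries of a passage with mark $l$ contain exactly $\mu=cK$ passages through $J_l$, and otherwise only unmarked wires. Here $c\ge1$ counts the letters of the two steps whose source is the marked lane. It is the same for all four marked vertices. The itinerary of an unmarked wire contains only unmarked wires.

By (6.3), an unmarked wire of level $j$ lasts at most $q_0^j$ iterates of $f$, where $q_0<\mu$. The maximal duration $d_j$ of a passage of level $j$ satisfies

$$d_j\le\mu d_{j-1}+\mathrm{const}\cdot q_0^{j-1}.$$

So $d_j\le\mathrm{const}\cdot\mu^j$, and the entrance itinerary of level $j$ ends before time $\mathrm{const}\cdot\mu^j$.

Let $\varphi$ be a continuous function equal to $1$ on the piece entering $J_0$, to $-1$ on the piece entering $J_1$, and to $0$ on all other pieces. At level $j\ge1$, the passage through $B_0$ adds $\mu^j$ to the Birkhoff sum of $\varphi$. The later passage through $B_1$ subtracts $\mu^j$. Nothing else contributes. Therefore, for every $x\in D$,

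$$\liminf_{p\to\infty}\frac1p\sum_{i<p}\varphi(f^i(x))\le0<\limsup_{p\to\infty}\frac1p\sum_{i<p}\varphi(f^i(x)).$$

This proves the theorem for surfaces.

If $\dim M\ge3$, embed a two-sphere in a coordinate ball and put the model on it. Since the model is isotopic to the identity, it extends to a diffeomorphism of $M$ which contracts the normal directions as strongly as we like.

By the persistence theorem for normally hyperbolic manifolds [HPS77, Theorem 4.1], every $C^k$-close diffeomorphism has an invariant $C^k$ sphere on which it is $C^k$-close to the model. The strong stable fibers define a continuous equivariant retraction of a neighborhood onto this sphere, and they are uniformly contracted. A component of the preimage of $D$ is then a historic wandering domain. ∎

For Theorem B we use the following result of Turaev [Tu15]. Let $B$ be the closed unit disk and $2\le r<\infty$. For $f$ in a residual subset of the absolute Newhouse domain, the maps $\psi^{-1}\circ f^p\circ\psi|_B$ are $C^r$-dense among the orientation-preserving embeddings of $B$ in $\mathbb R^2$. Here $p\ge1$, and $\psi$ ranges over the $C^r$ embeddings of $\mathbb R^2$ in $M$ for which the composition is defined.

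Historic behavior for $f^p$ need not pass to $f$. We therefore choose a target map which forces $p$ to be a first return time.

*Proof of Theorem B.* Construct an embedding $F_0$ of $B$ into its interior as follows. On an outer annulus, take the time-one map of a product flow in polar coordinates. Choose it with a normally repelling circle $\Sigma_1$ and, outside it, a normally attracting circle $\Sigma_2$. Each circle carries exactly two fixed points, both hyperbolic, and all orbits between the circles go from $\Sigma_1$ to $\Sigma_2$. Inside $\Sigma_1$, arrange that $F_0$ agrees with $\mathbf g$ on the pieces.

Compose with a monotone Dehn twist supported inside one fundamental annulus between the circles. The outer unstable branch of the saddle $q\in\Sigma_1$ then meets the stable manifold of the saddle in $\Sigma_2$ transversally, along exactly one orbit. After a small perturbation, all fixed points in $B$ are hyperbolic and have distinct Jacobians. These properties, and $\varepsilon_0$-closeness to $\mathbf g$ on the pieces, hold on an open set $\mathcal U$ of embeddings.

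The set of $f$ for which some $\psi^{-1}\circ f^p\circ\psi|_B$ lies in $\mathcal U$ is open. By Turaev's theorem, it is dense in the absolute Newhouse domain. Fix such an $f$, and identify $B$ with $\psi(B)$. Let $\Delta$ be the closed $f^p$-invariant disk bounded by $\Sigma_1$.

Suppose that $f^j(\Delta)$ meets $\Delta$. The set $f^j(\Delta)$ is compact, connected and $f^p$-invariant. Its fixed points for $f^p$ have the same Jacobians as those in $\Delta$, so it contains no fixed point of $\Sigma_2$. It therefore misses the open annulus between the circles. Thus $f^j(\Delta)\subset\Delta$, and equality holds because $f^{jp}(\Delta)=\Delta$.

It follows that $f^j$ fixes $q$ and preserves its outer unstable branch. It also preserves the unique $f^p$-orbit in that branch which converges to a saddle. This orbit is not periodic, so $p$ divides $j$.

The disks $f^j(\Delta)$, $0\le j<p$, are thus pairwise disjoint. Take the domain $D\subset\Delta$ given by the proof of Theorem A for $f^p$, and choose $\varphi$ supported in $\Delta$. Then $D$ is wandering for $f$, its iterates shrink, and the Birkhoff averages of $\varphi$ under $f$ diverge at every point of $D$. ∎
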